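\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\SS{{\mathbb S}^{d-1}}
\def\cL{{\mathcal L}}
\def\cF{{\mathcal F}}
\def\cS{{\mathcal S}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\cC{{\mathcal C}}
\def\nn{{\mathbf n}}
\def\xx{{\mathbf x}}
\def\XX{{\mathbf X}}
\def\YY{{\mathbf Y}}
\def\WW{{\mathbf W}}
\def\Exp{{\mathbf E}}
\def\one{{\mathbf 1}}
\def\eps{\varepsilon}
\def\xib{\overline{\xi}}

\title[Superdiffusion at all scatterer densities]{Superdiffusion in the periodic Lorentz gas at all scatterer densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a particle moving through a lattice of hard spheres, in any dimension, converges to Brownian motion under the normalization $\sqrt{T\log T}$ when the radius tends to zero and the time $T$ tends to infinity, with no relation between the two. We also prove the invariance principle for every fixed radius, with the covariance predicted by Dettmann. Both results rest on a stretched exponential mixing estimate, which is uniform for small radii and needs no hypothesis on the complexity of singularities.
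\end{abstract}

\maketitle

\section{Introduction}

A point particle reflected by a periodic array of convex bodies is the basic example of diffusion produced by a deterministic law. In the plane it is well understood. Bunimovich and Sinai \cite{BS} proved convergence to Brownian motion when the horizon is finite. For infinite horizon, Bleher \cite{Bl} predicted the normalization $\sqrt{T\log T}$, and this was established by Sz\'asz and Varj\'u \cite{SV} and by Chernov and Dolgopyat \cite{CD}. Much less is known in dimension $d\geq3$. After early work of Chernov \cite{Ch}, B\'alint and T\'oth \cite{BT08} proved exponential mixing for finite horizon under a hypothesis on the complexity of singularities. That hypothesis can fail \cite{BT12}, and it has not been verified in any example \cite{NT}. For infinite horizon, Dettmann \cite{De} conjectured the limiting covariance. N\'andori, Sz\'asz and Varj\'u \cite{NSV} proved the underlying tail asymptotics for free flights, but the limit theorem has, to our knowledge, remained open.

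Marklof and T\'oth \cite{MT} avoided these difficulties by passing first to the Boltzmann-Grad limit of Marklof and Str\"ombergsson \cite{MS}. They obtained a superdiffusive invariance principle in every dimension, letting first the radius $r\to0$ and then $T\to\infty$, and asked what happens in the joint limit. The best answer so far is due to B\'alint, Bruin and Terhesiu \cite{BBT}. They prove central and local limit theorems for the planar square lattice, provided that the logarithm of the number of collisions dominates a function of $r$. This function is not explicit, because it involves the unknown dependence of the mixing rate on $r$. A joint limit for randomly placed scatterers is treated in \cite{LT}.

Here we settle both problems for hard spheres. We prove the invariance principle in the unrestricted joint limit, and for each fixed radius, for all lattices and in all dimensions.

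We use the scaling of \cite{MT}. Let $\cL\subset\RR^d$, $d\geq2$, be a lattice of covolume one, and place a sphere of radius $r$ at each point of $r^{(d-1)/d}\cL$. The spheres are disjoint for $r<r_{\max}:=(\ell_\cL/2)^d$, where $\ell_\cL$ is the length of a shortest non-zero vector of $\cL$. The particle has unit speed and is reflected specularly. Its position at time $t$ is $\xx(t)$; a particle that starts inside a sphere stays at rest. We consider the random curve
\[
\XX_{T,r}(t):=\frac{\xx(tT)-\xx(0)}{\sqrt{T\log T}},\qquad t\in[0,1].
\]
The symbol $\Rightarrow$ denotes weak convergence in the uniform topology, $\WW$ is standard Brownian motion in $\RR^d$, and $V_m$ is the volume of the unit ball in $\RR^m$.

\begin{thm}\label{thm:joint}
Let the initial position and velocity have a fixed absolutely continuous distribution $\Lambda$ on $\RR^d\times\SS$. Then, as $r\to0$ and $T\to\infty$ in an arbitrary manner,
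\[
\XX_{T,r}\Rightarrow\Sigma_d\WW,\qquad \Sigma_d^2:=\frac{2^{1-d}V_{d-1}}{d^2(d+1)\zeta(d)} .
\]
\end{thm}

To state the result for fixed $r$, let $\cL^*$ be the dual lattice, write $\hat k=k/|k|$, and put
\begin{equation}\label{Dr}
D_r:=\frac{r\,V_{d-1}}{2dV_d(1-rV_d)}\sum_{k\in r^{1/d}\cL^*\ \mathrm{primitive}}\frac{(1-2|k|)_+^2}{|k|}\,\big(I-\hat k\otimes\hat k\big).
\end{equation}
The non-zero terms correspond to the slabs that are free of scatterers, and $D_r$ is the matrix predicted in \cite{De}. For $\cL=\ZZ^d$ it is positive definite for all $r<r_{\max}$.

\begin{thm}\label{thm:fixed}
Fix $r\in(0,r_{\max})$. Let $\Lambda$ be absolutely continuous, with the initial position almost surely outside the spheres. Then $\XX_{T,r}\Rightarrow D_r^{1/2}\WW$ as $T\to\infty$.
\end{thm}

Both theorems have discrete-time versions. Let $\mu$ be the invariant probability measure of the collision map. Under $\mu$ the outgoing velocity is uniform on $\SS$, and the exit parameter is uniform in the disc orthogonal to it. Let $\YY_{n,r}$ be the polygonal curve whose value at $t=j/n$ is the displacement after $j$ flights, divided by $\sqrt{n\log n}$. The mean free path is $\xib_r=(1-rV_d)/V_{d-1}$.

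\begin{thm}\label{thm:discrete}
(i) Let the initial velocity have a fixed absolutely continuous distribution, and let the exit parameter be uniform. Then $\YY_{n,r}\Rightarrow V_{d-1}^{-1/2}\Sigma_d\WW$ as $r\to0$ and $n\to\infty$ in an arbitrary manner.

(ii) For fixed $r\in(0,r_{\max})$ and any initial distribution that is absolutely continuous with respect to $\mu$, we have $\YY_{n,r}\Rightarrow(\xib_rD_r)^{1/2}\WW$ as $n\to\infty$.
\end{thm}

The main step is a mixing estimate. Let $\kappa_i$ be the lattice vector from the $i$th sphere hit to the next one. Put $\cF_j:=\sigma(\kappa_i:i<j)$ and $\cF^j:=\sigma(\kappa_i:i\geq j)$, and let
\[
\beta(n):=\Exp\sup_{H\in\cF^n}\big|\mu(H\mid\cF_0)-\mu(H)\big|
\]
be the coefficient of absolute regularity under $\mu$.

\begin{thm}\label{thm:mix}
For every $r\in(0,r_{\max})$ there are $C,\chi>0$ such that $\beta(n)\leq Ce^{-\chi\sqrt n}$ for all $n$. There is $r_0>0$ such that $C$ and $\chi$ can be chosen independently of $r\in(0,r_0]$.
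\end{thm}

For $r>r_0$ the proof uses the known K-property of the collision map (Theorem \ref{thm:K}). For $r\leq r_0$, and hence for Theorem \ref{thm:joint}, no ergodic property is imported, and neither is the Boltzmann-Grad limit. We treat only specular reflection, whereas the iterated limit in \cite{MT} covers more general scattering maps. We also do not obtain an exponential rate in Theorem \ref{thm:mix}.

Our starting point is to count itineraries, weighted by the inverse of the unstable Jacobian, rather than to follow the pieces into which singularities cut a wave front. If an orbit stays away from grazing collisions, its neighbours can be continued through the scatterers that would obstruct them, and the resulting sets of virtual orbits are disjoint for different itineraries. Grazing collisions, on the other hand, have small total weight. These two facts together bound the weighted count, and this bound replaces the usual growth lemma.

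Several ingredients have precedents. Sums of inverse Jacobians were studied for planar billiards by Baladi and Demers \cite{BD}, and the role of a gap in the growth rate for bad orbits is familiar from strong positive recurrence \cite{BCS}. Lemma \ref{lem:Q} is a finite-difference version of the monotone quadratic form of billiard theory \cite{Wo}. The construction of orbits by convex minimization is in the spirit of \cite{BFK}, and the final coupling is of the type used in \cite{BFG}. The separation of long flights is a key step in the planar theory \cite{SV,CD}.

\section{The collision map}\label{sec:map}

We dilate space by $1/r$. The scatterers are then unit balls centred at the points of $\Gamma:=r^{-1/d}\cL$, a lattice of covolume $1/r$ with dual $\Gamma^*=r^{1/d}\cL^*$. Fix $r_1<r_{\max}$ and let $r\leq r_1$. \emph{Unless stated otherwise, all constants, including those implied by $\ll$ and $O(\cdot)$, depend only on $\cL$ and $r_1$.} The letters $C,\chi$ denote positive constants that may change from line to line. Let $\tau_*\in(0,1]$ be a lower bound for the distance between two balls. This distance is also $\gg r^{-1/d}$.

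The $i$th collision takes place at $q_i=a_i+\nn_i$, with $a_i\in\Gamma$ and $|\nn_i|=1$, and is followed by the $i$th flight, with velocity $v_i$ and length $\tau_i$. Thus
\begin{equation}\label{orbit}
q_{i+1}-q_i=\tau_iv_i,\qquad v_i-v_{i-1}=2c_i\nn_i,
\end{equation}
where $c_i=\nn_i\cdot v_i\in(0,1]$. We put $\kappa_i=a_{i+1}-a_i$, and write $\xi_i=r\tau_i$ for the flight time in the original units. The \emph{clearance} $\delta_i$ is the distance from $[q_i,q_{i+1}]$ to the balls other than those at $a_i$ and $a_{i+1}$. The collision map $(\nn_i,v_i)\mapsto(\nn_{i+1},v_{i+1})$ preserves the probability measure $d\mu\propto(\nn\cdot v)_+\,d\nn\,dv$, and $\Exp$ denotes expectation under $\mu$. The measure $dv$ on $\SS$ is normalized, and $|U|$ is the measure of $U\subset\SS$.

A \emph{segment} of length $n\geq0$ is a piece of orbit, modulo $\Gamma$, which consists of the collisions $0,\ldots,n$, the flights between them, and the \emph{end velocities} $v_{-1}$ and $v_n$. Its \emph{word} is $(\kappa_0,\ldots,\kappa_{n-1})$. We will shift indices when convenient.

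We need two weaker notions. A \emph{relaxed segment} is a solution of \eqref{orbit} with unit vectors $v_i$, $\tau_i>0$, $|\nn_i|\leq1$ and $c_i\geq0$, such that $c_i=0$ unless $|\nn_i|=1$. Its flights may cross scatterers. Note that $2c_i=|v_i-v_{i-1}|$. It is \emph{virtual} if all $c_i>0$, so that all its collisions are genuine reflections. For every word of non-zero lattice vectors and every pair of end velocities there is a relaxed segment. Indeed, \eqref{orbit} are the Lagrange conditions for a minimum of
\[
v_{-1}\cdot q_0+\sum_{i<n}|q_{i+1}-q_i|-v_n\cdot q_n
\]
over the product of the closed balls.

\begin{lem}\label{lem:Q}
Let $z$ be a virtual and $z'$ a relaxed segment with the same word. Put $Q_i=(q_i-q_i')\cdot(v_{i-1}-v_{i-1}')$ and $Q_i^+=(q_i-q_i')\cdot(v_i-v_i')$. Then
\[
Q_i^+-Q_i\geq c_i|q_i-q_i'|^2,\qquad Q_{i+1}-Q_i^+\geq\tau_*|v_i-v_i'|^2 .
\]
In particular, $z=z'$ if the end velocities agree.
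\end{lem}

\begin{proof}
By \eqref{orbit}, the first difference is $2c_i(1-\nn_i\cdot\nn_i')+2c_i'(|\nn_i'|^2-\nn_i\cdot\nn_i')$. The second summand is non-negative, and $2(1-\nn_i\cdot\nn'_i)\geq|\nn_i-\nn_i'|^2$. The second difference equals $\frac12(\tau_i+\tau_i')|v_i-v_i'|^2$.
\end{proof}

We recall how a wave front evolves along a virtual segment \cite{SC,BCST03}. Its curvature operators before and after the $i$th collision are symmetric operators $B_i^-$ on $v_{i-1}^\perp$ and $B_i^+$ on $v_i^\perp$, which we extend by zero to $\RR^d$. They satisfy
\begin{equation}\label{ric}
B_i^+=\mathsf R_iB_i^-\mathsf R_i+\Theta_i,\qquad B_{i+1}^-=B_i^+(I+\tau_iB_i^+)^{-1}.
\end{equation}
Here $\mathsf R_i$ is the reflection in $\nn_i^\perp$, and $\Theta_i$ has the quadratic form $2c_i|u|^2+2c_i^{-1}(u\cdot\nn_i)^2$ on $v_i^\perp$. Its eigenvalues are $2/c_i$ (once) and $2c_i$ ($d-2$ times). We take $B_0^-=0$ unless stated otherwise, so that $0\leq B_i^-\leq\tau_*^{-1}$ for all $i$. Set
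\[
J_i:=\det(I+\tau_iB_i^+)\quad(i<n),\qquad J_n:=\det\big(B_n^+|_{v_n^\perp}\big),
\]
\[
J(z):=J_0\cdots J_{n-1},\qquad \sigma(z):=\frac1{J(z)J_n}.
\]
For fixed $v_{-1}$, the product $J(z)J_n$ is the Jacobian of the map from the initial impact parameter to $v_n$. By Lemma \ref{lem:Q}, the end velocities are therefore coordinates on the virtual segments with a given word, and in these coordinates
\begin{equation}\label{density}
d\mu=C_d\,\sigma(z)\,dv_{-1}\,dv_n ,
\end{equation}
with $C_d$ depending only on $d$. On the left, $\mu$ may be evaluated at any one of the collisions, since a virtual flight is a true flight in a billiard with two balls and thus preserves $\mu$.

The maps in \eqref{ric} preserve the order of symmetric operators. Hence, if $z$ is cut at a collision into consecutive segments $z^1,z^2$ (both containing this collision), then
\begin{equation}\label{super}
J(z)\geq J(z^1)J(z^2),\qquad \sigma(z)\leq\sigma(z^2)/J(z^1).
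\end{equation}

\section{Outline of the proof of the invariance principle}\label{sec:outline}

We reduce the invariance principle under $\mu$ to Theorem \ref{thm:mix} and two estimates on long flights. The first is a uniform counterpart of the tail asymptotics known for fixed $r$ \cite{NSV} and in the Boltzmann-Grad limit \cite{MS2}; see also \cite{BGW}.

\begin{prop}\label{prop:tail}
For $x\geq1$,
\[
\mu(\xi_0>x)\ll x^{-2},\qquad \Exp\big(\xi_0^2\,v_0\otimes v_0\,\one_{\{\xi_0\leq x\}}\big)=2\xib_rD_r\log x+O(1).
\]
Moreover $D_r\to\Sigma_d^2I$ as $r\to0$.
\end{prop}

\begin{prop}\label{prop:pair}
Let $\eta=1/(16d)$. For all $k\geq1$ and $x,y\geq1$,
\[
\mu(\xi_0>x,\ \xi_k>y)\ll(xy)^{-1-\eta}.
\]
\end{prop}

We consider two regimes: either $r\to0$, in which case $(\xib,D):=(V_{d-1}^{-1},\Sigma_d^2I)$, or $r$ is fixed and $(\xib,D):=(\xib_r,D_r)$. Put $X_j:=r\kappa_j$. Let $S(t)$, $t\geq0$, be the polygonal curve with $S(j)=X_0+\cdots+X_{j-1}$, and let $S_n(t):=S(nt)/\sqrt{n\log n}$.

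\begin{thm}\label{thm:stat}
In both regimes, $S_n\Rightarrow(\xib D)^{1/2}\WW$ under $\mu$ as $n\to\infty$.
\end{thm}

\begin{proof}
Since $|X_j-\xi_jv_j|\leq2r$, both propositions hold with $X_j$ in place of $\xi_jv_j$ and $|X_j|$ in place of $\xi_j$. For an interval $\mathcal I$, let $X_j^{\mathcal I}:=X_j\one_{\{|X_j|\in\mathcal I\}}$. These variables are centred, by the symmetry $q\mapsto-q$. Split them according to the dyadic size of $|X_j|$, counting $|X_j|\leq2$ as size one. Pieces of sizes $x,y$ at distance $k\geq1$ have covariance
\[
\ll\min\big(xy\,\beta(k-1),\,(xy)^{-\eta}\big)\ll\beta(k-1)^{\eta/4}(xy)^{-\eta/2}.
\]
This is summable over $x,y,k$. So for any set of $m$ indices, uniformly in $\mathcal I$,
\begin{equation}\label{var}
\operatorname{Cov}\Big(\sum_jX_j^{\mathcal I}\Big)=m\,\Exp\big(X_0^{\mathcal I}\otimes X_0^{\mathcal I}\big)+O(m).
\end{equation}

Let $u_1=\sqrt n(\log n)^{-5}$, $u_2=\sqrt n(\log n)^{1/4}$, $\ell_1=\lceil(\log n)^3\rceil$ and $\ell_2=\lceil(\log n)^4\rceil$. The joint law of at most $n$ blocks of variables, separated by gaps of length $\geq\ell_1$, is within $n\beta(\ell_1)\to0$ of the product law in total variation. We may therefore treat such blocks as independent.

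With probability $1-O(n/u_2^2)\to1$, no $|X_j|$ with $j<n$ exceeds $u_2$. Next take $\mathcal I=(u_1,u_2]$, so that $\Exp|X_0^{\mathcal I}|^2\ll\log\log n$, and divide time into blocks of length $\ell_1$. Apply Kolmogorov's inequality and \eqref{var} to the even and the odd blocks separately. This shows that the maximal partial sum of $X^{\mathcal I}_j$ at the ends of blocks is $o(\sqrt{n\log n})$ in probability. By Proposition \ref{prop:pair}, the probability that some block has two non-zero terms is $\ll n\ell_1u_1^{-2-2\eta}\to0$. Outside this event the fluctuation within a block is at most $u_2=o(\sqrt{n\log n})$.

It remains to treat $\mathcal I=[0,u_1]$, for which
\[
\Exp(X_0^{\mathcal I}\otimes X_0^{\mathcal I})=\xib_rD_r\log n+O(\log\log n).
\]
Use alternating blocks of lengths $\ell_2$ and $\ell_1$. Every partial sum within a block is bounded by $\ell_2u_1=o(\sqrt n)$. The short blocks have total variance $\ll(\ell_1/\ell_2)\,n\log n$, and are negligible by Kolmogorov's inequality. The sums over the long blocks are centred and identically distributed, with total covariance $(\xib D+o(1))\,n\log n$. The Donsker--Prokhorov theorem for triangular arrays satisfying Lindeberg's condition \cite{Bi} completes the proof.
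\end{proof}

Section \ref{sec:long} contains the geometry of numbers that we need, including the proof of Proposition \ref{prop:tail}. Section \ref{sec:count} gives a first bound for the weighted number of itineraries, and Section \ref{sec:pert} studies perturbations of an orbit. These are combined in Section \ref{sec:Z}, where we also prove Proposition \ref{prop:pair}. Sections \ref{sec:good} and \ref{sec:mix} establish Theorem \ref{thm:mix}. Sections \ref{sec:initial} and \ref{sec:time} deduce Theorems \ref{thm:joint}--\ref{thm:discrete} from Theorem \ref{thm:stat}.

\section{Long flights}\label{sec:long}

\begin{lem}\label{lem:graze}
Every flight satisfies $\xi_i\ll\min(c_i^{-1},c_{i+1}^{-1})^{2(d-1)}$.
\end{lem}

\begin{proof}
The line of flight has distance $\sqrt{1-c_i^2}\leq1-c_i^2/2$ from $a_i$, and its point nearest to $a_i$ is $q_i-c_iv_i$. Suppose that $b\in\Gamma\setminus\{0\}$ has $0\leq b\cdot v_i\leq\tau_i$ and distance less than $c_i^2/2$ from $\RR v_i$. Then $b\cdot v_i>1$, so the flight enters the ball at $a_i+b$, which is impossible. Thus each cylinder of length $\tau_i$ and diameter $c_i^2/3$ parallel to $v_i$ contains at most one lattice point. Averaging over translates gives $r\tau_ic_i^{2(d-1)}\ll1$. Reverse time to get the bound with $c_{i+1}$.
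\end{proof}

We use Khinchine's flatness theorem \cite[Ch.~VII]{Ba}. It provides $f=f(d)\geq1$ such that, if a convex body $\cC$ of dimension at most $d$ has no point of a lattice in its interior, then its width $\max_{\cC}k\cdot q-\min_{\cC}k\cdot q$ is at most $f$ for some non-zero vector $k$ of the dual lattice. We may take $k$ primitive.

For $x>0$ put $t=x/r$. A line segment $[q,q+tv]$ avoids the open balls if and only if its closed unit neighbourhood has no lattice point in its interior. The width of this body is the norm
\[
\|k\|:=2|k|+t|k\cdot v| .
\]
Let $U_x$ be the set of $v\in\SS$ for which $\|k\|\leq f$ for some $k\in\Gamma^*\setminus\{0\}$. Then $\xi_i\geq x$ implies $v_i\in U_x$. For $U\subset\SS$, let $\vartheta(U)$ be the supremum of $s^{2-d}|U\cap\text{cap}|$ over all $s>0$ and all caps of radius $s$. Note that $|U|\ll\vartheta(U)\ll1$. A strip $|k\cdot v|\leq f/t$ has $\vartheta\ll1/(t|k|)$, and
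\begin{equation}\label{dualsum}
\sum_{k\in\Gamma^*,\ 0<|k|\leq\rho}\frac r{|k|}\ll\rho^{d-1}.
\end{equation}
Therefore
\begin{equation}\label{Ux}
\vartheta(U_x)\ll1/x .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
Let $\pi(v)$ be the proportion of $q\in\RR^d/\Gamma$ for which $[q,q+tv]$ avoids the open balls. The billiard flow is a suspension over the collision map, so
\[
M(x):=\Exp\big((\xi_0-x)_+\,v_0\otimes v_0\big)=\frac{\xib_r}{1-rV_d}\int\pi(v)\,v\otimes v\,dv .
\]
We claim that, for large $x$ and $h:=x^{1/(2d+1)}$,
\begin{equation}\label{piv}
\int\Big|\pi(v)-\frac12\sum_{k\ \mathrm{primitive}}(1-\|k\|)_+\Big|\,dv\ll\frac1{hx}.
\end{equation}
The integrand vanishes outside $U_x$. Call $v\in U_x$ exceptional if there are linearly independent $k,k'\in\Gamma^*$ with $\|k\|,\|k'\|\leq h$.

Suppose that $v\in U_x$ is not exceptional, and let $\pm k$ be the only primitive vectors with $\|k\|\leq f$. Write the unit neighbourhood of $[q,q+tv]$ as $p+\cC$ with $\cC=-\cC$. With probability $(1-\|k\|)_+$ it meets none of the hyperplanes $k\cdot a\in\ZZ$, so $\pi(v)\geq(1-\|k\|)_+$. Conversely, assume that it has no interior lattice point, and that one of these hyperplanes meets $p+(1-s)\cC$, where $0<s<1$. Then a translate of $s(\cC\cap k^\perp)$ has no point of $\Gamma\cap k^\perp$ in its relative interior. The non-zero dual vectors of this lattice are the restrictions of the $k'\in\Gamma^*\setminus\ZZ k$. By the Hahn--Banach theorem, the corresponding width of $\cC\cap k^\perp$ is
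\[
\min_{u\in\RR}\|k'+uk\|\geq h-f/2\geq h/2 .
\]
Flatness gives $s\leq2f/h$. Taking $s=3f/h$, we conclude that $\pi(v)\leq(1-(1-s)\|k\|)_+\leq(1-\|k\|)_++O(1/h)$. By \eqref{Ux}, such $v$ contribute $O(1/(hx))$ to \eqref{piv}.

If $d=2$ there are no exceptional $v$, since they would give $r\leq|k\wedge k'|\leq h^2/t<r$. Let $d\geq3$. At an exceptional $v$ the integrand is bounded by the number of pairs $(k,k')$. Each pair has $|k|,|k'|\leq h$ and occurs on a set of measure $\ll(h/t)^2/|k\wedge k'|$. For the fixed lattice $\cL^*$ and $\rho\gg1$, the sum over independent pairs satisfies
\[
\sum_{|k|,|k'|\leq\rho}\frac1{|k\wedge k'|}\ll\sum_{0<|k|\leq\rho}\Big(\frac{\rho^{d-1}}{|k|}+\rho\Big)\ll\rho^{2d-2}.
\]
Here the two terms come from the $k'$ at distance $\geq1$ and $<1$ from $\RR k$. Rescaling to $\Gamma^*$, we find that the exceptional $v$ contribute $\ll(h/t)^2h^{2d-2}r^{-2}=h^{2d}x^{-2}=1/(hx)$. This proves \eqref{piv}.

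Since $t|k|\gg x$, integration in the variable $\hat k\cdot v$ gives, for $|k|\leq\frac12$,
\[
\int(1-\|k\|)_+\,v\otimes v\,dv=\frac{V_{d-1}}{dV_d}\,\frac{(1-2|k|)^2}{t|k|}\,(I-\hat k\otimes\hat k)+O\Big(\frac1{xt|k|}\Big).
\]
With \eqref{dualsum} and \eqref{piv} we get $M(x)=\xib_rD_r/x+O(x^{-1-1/(2d+1)})$, where $D_r=O(1)$. Hence $\mu(\xi_0>2x)\leq\operatorname{tr}M(x)/x\ll x^{-2}$. The truncated second moment follows, because it differs from $2\int_0^xM(y)\,dy$ by $O(x\,\Exp(\xi_0\one_{\{\xi_0>x\}}))=O(1)$.

Finally, primitive vectors have density $1/\zeta(d)$, and \eqref{dualsum} controls the singularity at the origin in \eqref{Dr}. Thus
\[
D_r\to\frac{V_{d-1}}{2\zeta(d)}\,\frac{d-1}d\int_0^{1/2}(1-2\rho)^2\rho^{d-2}\,d\rho\;I=\Sigma_d^2I. \qedhere
\]
\end{proof}

We also need three counting lemmas.

\begin{lem}\label{lem:visible}
Let $1\leq\rho\ll R$. Consider the vectors that occur as $\kappa_i$ for a flight with $R\leq\tau_i<2R$. The number of those within distance $\rho$ of a given line through the origin is
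\[
\ll\varpi(R)\,R\rho^{d-2},\qquad\text{where }\varpi(R):=\min(1,r^{1/d}+rR).
\]
\end{lem}

\begin{proof}
We may assume $R\gg r^{-1/d}$. The vectors lie in a cylinder of radius $\rho$ and length $O(R)$. The total number of lattice points in it is $\ll r^{1/d}R(1+r^{1/d}\rho)^{d-1}\ll R\rho^{d-2}(r^{1/d}+r\rho)$. This suffices if $\rho\leq1/r$.

If $\rho>1/r$, then $\varpi(R)\gg1$. By flatness, each of our vectors $\kappa$ satisfies $|k\cdot\kappa|\leq f$ for some primitive $k$ with $|k|\leq f$. For given $k$ it thus lies in one of $O(1)$ lattice hyperplanes. The lattice $\Gamma\cap k^\perp$ has covolume $|k|/r$, and all its successive minima exceed one. By Minkowski's second theorem it has a fundamental domain of diameter $\ll1/r<\rho$. Every hyperplane section of the cylinder, enlarged by $O(\rho)$, has volume $\ll R\rho^{d-2}$, so each hyperplane contributes $\ll R\rho^{d-2}r/|k|$ points. Now sum over $k$ with \eqref{dualsum}.
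\end{proof}

\begin{lem}\label{lem:tangent}
Let $0<s\leq\tau_*/2$. The set of $(\nn,v)$ for which the distance from the line $\nn+\RR v$ to some $b\in\Gamma$ with $0<|b|\leq R$ lies in $[1-s,1+s]$ has $\mu$-measure $\ll s\,rR$.
\end{lem}

\begin{proof}
For fixed $\nn$ and $b$ the directions in question have measure $\ll s|b|^{1-d}$. Sum over $b$.
\end{proof}

Call $b\in\Gamma\setminus\{0\}$ \emph{clear} if $[0,b]$ has distance more than $3$ from $\Gamma\setminus\{0,b\}$. No third ball can then obstruct a flight between the balls at $0$ and $b$.

\begin{lem}\label{lem:clear}
Let $0<s<1$. For all sufficiently small $r$, every cap of radius $s$ contains the directions of $\gg_sr^{1-d}$ clear vectors of length at most $1/r$.
\end{lem}

\begin{proof}
Let $R=\rho/r$ with $\rho\in(0,1)$ fixed. For small $r$, each cap contains the directions of $\gg s^{d-1}\rho^dr^{1-d}$ primitive vectors of length at most $R$. (It suffices to check this for finitely many caps of radius $s/3$.) If such a vector $b$ is not clear, there is $b'\in\Gamma$ with $|b'|\leq2R$ and $0<|b\wedge b'|\leq3R$. In a fixed basis of the lattice, this gives independent $m,m'\in\ZZ^d$ with entries bounded by $X=CRr^{1/d}$ and $2\times2$ minors bounded by $Y=CRr^{2/d}$.

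To count these pairs, assume that $m_1$ is the entry of $m$ of largest modulus, and fix $(m_1,m_1')$, with greatest common divisor $g$. The minors $m_1m_j'-m_jm_1'$ are multiples of $g$ and do not all vanish, so $g\leq Y$. Each takes at most $3Y/g$ values. Its value determines $m_j$ modulo $m_1/g$, which leaves at most $3g$ choices for $(m_j,m_j')$. So there are $\ll X^2Y^{d-1}\ll\rho^{d+1}r^{1-d}$ pairs. Choose $\rho$ small in terms of $s$.
\end{proof}

\section{Counting itineraries}\label{sec:count}

For a set $E$ of segments of length $n$ and for $U\subset\SS$, define
\begin{align*}
Z(E)&:=\sum_w\sup\{1/J(z):z\in E\text{ has word }w\},\\
Z_U(E)&:=\sum_w\int_U\sup\{\sigma(z):z\in E\text{ has word }w\text{ and }v_n=v\}\,dv,
\end{align*}
with $\sup\emptyset=0$ and with upper integrals. Both are subadditive in $E$. If each segment of $E$ is cut at its $j$th collision into a segment of $E^1$ and one of $E^2$, then \eqref{super} gives
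\begin{equation}\label{submult}
Z(E)\leq Z(E^1)Z(E^2),\qquad Z_U(E)\leq Z(E^1)Z_U(E^2).
\end{equation}

\begin{prop}\label{prop:count}
Let $g_0,\ldots,g_n\in\{1,\frac12,\frac14,\ldots\}$ and $\bar v\in\SS$. Let $E$ be the set of segments with $g_i\leq c_i<2g_i$ for all $i$ and $|v_{-1}-\bar v|\leq g_0$. Then
\[
Z(E)\leq C^n\prod_{i<n}g_i^{3/4},\qquad Z_U(E)\leq\vartheta(U)\,C^{n+1}\prod_{i\leq n}g_i^{3/4}.
\]
\end{prop}

\begin{proof}
Fix in addition powers of two $R_i$ with $R_i\leq\tau_i<2R_i$. Starting from $y_0=1$ and $p_{-1}=0$, define
\[
p_i=p_{i-1}+g_iy_i,\qquad y_{i+1}=\max(y_i,R_ip_i).
\]
We claim that two such segments which share $\kappa_0,\ldots,\kappa_{i-1}$ satisfy
\begin{equation}\label{spread}
|v_i-v_i'|\leq10\,p_i/y_i .
\end{equation}
A collision changes each velocity by less than $4g_i$, so this holds for $i=0$. If it holds for $i$ and also $\kappa_i=\kappa_i'$, then $|v_i-v_i'|\leq4/R_i$. Hence $|v_i-v_i'|\leq10\min(p_i/y_i,1/R_i)=10p_i/y_{i+1}$, and the next collision adds at most $8g_{i+1}$. This proves \eqref{spread}.

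Given the earlier letters, $\kappa_i$ therefore lies within $\rho=22\,y_{i+1}/y_i$ of a fixed line. Here $\rho\ll R_i$, because $p_i/y_i\leq1+2/\tau_*$. By Lemma \ref{lem:visible}, the number of words is at most
\begin{equation}\label{words}
C^n\,y_n^{d-2}\prod_{i<n}\varpi(R_i)R_i .
\end{equation}

To bound the Jacobian, put $Y_0=1$, $P_{-1}=0$, $P_i=P_{i-1}+g_iY_i$ and $Y_{i+1}=Y_i+\tau_iP_i$. By induction, $Y_i\geq y_i$ and $P_i\geq p_i$. Also by induction, \eqref{ric} gives $B_i^+\geq P_i/Y_i$ on $v_i^\perp$. The largest eigenvalue of $B_i^+$ is at least $2/c_i\geq1/g_i$. Thus $J_i\geq(R_i/g_i)(Y_{i+1}/Y_i)^{d-2}$ for $i<n$, and $J_n\geq g_n^{-1}(P_n/Y_n)^{d-2}$. It follows that
\[
\frac1{J(z)}\leq y_n^{2-d}\prod_{i<n}\frac{g_i}{R_i},\qquad \sigma(z)\leq g_n\,p_n^{2-d}\prod_{i<n}\frac{g_i}{R_i}.
\]
By \eqref{words}, the contribution to $Z(E)$ is at most $C^n\prod_{i<n}\varpi(R_i)g_i$. For a given word, \eqref{spread} confines $v_n$ to a cap of radius $10p_n/y_n$. So the contribution to $Z_U(E)$ is at most $\vartheta(U)C^{n+1}g_n\prod_{i<n}\varpi(R_i)g_i$.

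By Lemma \ref{lem:graze}, only values $r^{-1/d}\ll R_i\ll g_i^{-2(d-1)}/r$ occur. The sum of $\varpi(R_i)$ over these is $\ll\log(2/g_i)\ll g_i^{-1/4}$.
\end{proof}

Let $\gamma\in(0,\frac12]$. We call a collision \emph{regular} if $c_i\geq\gamma$, and \emph{irregular} otherwise. Suppose that the segments in $E$ have length $n$ and satisfy $\prod_{i\leq n}c_i\leq s$, and that either they all have the same $v_{-1}$ or they all begin with a regular collision. In the second case we cover $\SS$ by $O_\gamma(1)$ caps of radius $\gamma/2$. Summing Proposition \ref{prop:count} over the $g_i$, with $\prod g_i^{3/4}\leq s^{1/2}\prod g_i^{1/4}$, we obtain
\begin{equation}\label{crude}
Z_U(E)\ll_\gamma\vartheta(U)\,C_1^ns^{1/2},\qquad Z(E)\ll_\gamma C_1^ns^{1/2},
\end{equation}
where the second bound requires the last collision to be regular. The constant $C_1$ does not depend on $\gamma$. \emph{We now fix $\gamma$ so that $C_1\gamma^{1/16}\leq\frac12$.}

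Let $\cS_n$ be the set of segments of length $n$ whose first and last collisions are regular, and put $Z_n:=Z(\cS_n)$. By \eqref{density},
\begin{equation}\label{muZ}
\mu(E)\ll Z(E)\qquad(E\subset\cS_n).
\end{equation}
We record two consequences of \eqref{crude}. First,
\begin{equation}\label{many}
Z(z\in\cS_n:\text{at least }n/8\text{ collisions are irregular})\ll2^{-n}.
\end{equation}
Second, suppose in the setting of \eqref{crude} that the collisions $1,\ldots,n-1$ are irregular and that $\min_ic_i\leq s$. Then $\prod c_i\leq s^{1/2}\gamma^{(n-1)/2}$, and so
\begin{equation}\label{exc}
Z_U(E)\ll\vartheta(U)\,2^{-n}s^{1/4},\qquad Z(E)\ll2^{-n}s^{1/4},
\end{equation}
again with a regular last collision in the second bound. Taking $U=\SS$ and using \eqref{density}, we see that $\mu$-almost every orbit has infinitely many regular collisions in both directions of time.

\section{Perturbation of orbits}\label{sec:pert}

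Put $\lambda:=1+2\gamma\tau_*$ and $\eps:=\frac1{100}\log\lambda$. In this section $z$ is a segment of length $n$, and $z'$ is a relaxed segment with the same word. We write $N(i,j)$ for the number of regular collisions of $z$ between $i$ and $j$ inclusive, in either order, and set
\[
\Delta_i:=|q_i-q_i'|+|v_{i-1}-v_{i-1}'|+|v_i-v_i'| .
\]

\begin{lem}\label{lem:contract}
For $0\leq i\leq n$,
\[
c_i\Delta_i^2\ll|v_{-1}-v_{-1}'|\,\lambda^{-N(0,i)}+|v_n-v_n'|\,\lambda^{-N(i,n)} .
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:Q}, the sequence $Q_0,Q_0^+,Q_1,\ldots,Q_n^+$ is non-decreasing. At a regular collision $i<n$,
\[
Q_{i+1}-Q_i\geq\gamma|q_i-q_i'|^2+\tau_*|v_i-v_i'|^2\geq(\lambda-1)|Q_i^+| .
\]
So $Q_{i+1}\geq\lambda Q_i$ if $Q_i\geq0$, and $Q_i\leq\lambda Q_{i+1}$ if $Q_{i+1}\leq0$. Since $|Q_0|\leq2|v_{-1}-v_{-1}'|$ and $|Q_n^+|\leq2|v_n-v_n'|$, both $|Q_i|$ and $|Q_i^+|$ obey the stated bound. Now apply Lemma \ref{lem:Q} again.
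\end{proof}

In particular, almost every orbit is determined by the sequence $(\kappa_i)_{i\in\ZZ}$.

In the next two lemmas we allow arbitrary initial curvatures $0\leq B_0^-,{B_0'}^-\leq\tau_*^{-1}$ in \eqref{ric}, and write $e_i$ for the operator norm of $B_i^--{B_i'}^-$.

\begin{lem}\label{lem:distort}
If $\Delta_i\leq c_i$ for all $i$, then $z'$ is virtual and $c_i'\geq c_i/2$. Moreover, with $\Delta_{n+1}:=0$,
\[
e_i\ll e_0\lambda^{-N(0,i)}+\sum_{l\leq i}c_l^{-2}\Delta_l\lambda^{-N(l,i)},\qquad
\Big|\log\frac{J_i}{J_i'}\Big|\ll c_i^{-1}e_i+c_i^{-3}\Delta_i+\Delta_{i+1}.
\]
\end{lem}

\begin{proof}
The first claim follows from $2c_i=|v_i-v_{i-1}|$. Conjugate ${B_i'}^+$ by a rotation that takes $v_i'$ to $v_i$ and is within $\Delta_i$ of the identity. Call the result $B'$, and put $B=B_i^+$. On $v_i^\perp$ we have $B\geq2c_i$ and $B'\geq c_i$, and by \eqref{ric} the norm of $B-B'$ is at most $e_i+Cc_i^{-2}\Delta_i$. Also $|\tau_i-\tau_i'|\leq\Delta_i+\Delta_{i+1}$. The bound for $J_i/J_i'$ follows by differentiating $\log\det$ along a linear interpolation. Next,
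\[
B(I+\tau B)^{-1}-B'(I+\tau B')^{-1}=(I+\tau B)^{-1}(B-B')(I+\tau B')^{-1},
\]
and the $\tau$-derivative of $B(I+\tau B)^{-1}$ is bounded by $\tau_*^{-2}$. Hence
\[
e_{i+1}\leq(1+2\tau_*c_i)^{-1}e_i+C(c_i^{-2}\Delta_i+\Delta_{i+1}).
\]
The first factor is at most $\lambda^{-1}$ at a regular collision, and iteration gives the bound for $e_i$.
\end{proof}

Let $K$ be a positive integer. A collision $j$ of a segment or of a full orbit is \emph{$K$-hyperbolic} if, for each of its collisions $i$,
\begin{itemize}
\item[(a)] $c_i\geq e^{-\eps(K+|i-j|)}$, and
\item[(b)] at most $\frac12(K+|i-j|)$ collisions between $i$ and $j$ inclusive are irregular.
\end{itemize}
It is \emph{$K$-good} if in addition, for each of its flights $i$,
\begin{itemize}
\item[(c)] $\delta_i\geq e^{-\eps(K+|i-j|)}$.
\end{itemize}

\begin{lem}\label{lem:pert}
There is a constant $A$ with the following property. Let $\cP\subset\{0,n\}$ be a non-empty set of $K$-hyperbolic collisions of $z$, and put $\theta_i:=e^{-\eps(K+\operatorname{dist}(i,\cP))}$. Let $\alpha:=|v_{-1}-v_{-1}'|+e_0$ and $\omega:=|v_n-v_n'|$. Assume that $\alpha=0$ if $0\notin\cP$, that $\omega=0$ if $n\notin\cP$, and that $\psi:=e^{AK}(\alpha+\omega)^{1/2}\leq1$. Then $z'$ is virtual, and
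\[
c_i'\geq\frac{\theta_i}2,\qquad\Delta_i\leq\frac{\theta_i^2}{100},\qquad\sum_{i=0}^n\Big|\log\frac{J_i}{J_i'}\Big|\leq\psi .
\]
If the collisions in $\cP$ are $K$-good, then $z'$ is a true segment.
\end{lem}

\begin{proof}
For $j\in\cP$, condition (b) gives $N(j,l)\geq\frac12(|l-j|-K)$. By Lemma \ref{lem:contract} and (a),
\[
\frac{\Delta_l}{(\alpha+\omega)^{1/2}}\ll\sum_{j\in\cP}c_l^{-1/2}\lambda^{-N(j,l)/2}\leq\sum_{j\in\cP}e^{26\eps K-24\eps|l-j|}.
\]
For large $A$ this implies $\Delta_l\leq\theta_l^2/100$. Since $c_l\geq\theta_l$, Lemma \ref{lem:distort} applies. Insert the first of the displayed bounds into it, and use
\[
N(l,i)+\tfrac12N(j,l)\geq\tfrac14N(j,i)+\tfrac14N(j,l).
\]
This gives
\[
\sum_i\Big|\log\frac{J_i}{J_i'}\Big|\ll(\alpha+\omega)^{1/2}\sum_{j\in\cP}\Big(\sum_lc_l^{-4}\lambda^{-N(j,l)/4}\Big)^2\ll(\alpha+\omega)^{1/2}e^{34\eps K},
\]
which is at most $\psi$ for large $A$. Finally, the $i$th flight of $z'$ stays within $\max(\Delta_i,\Delta_{i+1})<\theta_i$ of that of $z$. Under (c) it is therefore unobstructed.
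\end{proof}

\section{The partition function}\label{sec:Z}

We now improve the exponential bound for $Z_n$ given by \eqref{crude} to a uniform bound. Let $\cH_{n,K}\subset\cS_n$ consist of the segments whose first and last collisions are $K$-hyperbolic.

\begin{lem}\label{lem:virtual}
There is a constant $A_1$ such that $Z(\cH_{n,K})\ll e^{A_1K}$ and, for $n/4\leq i\leq3n/4$,
\[
Z\big(z\in\cH_{n,K}:c_i\geq e^{-K},\ \delta_i<e^{-\eps n/4}\big)\ll e^{A_1K-\eps n/4}.
\]
\end{lem}

\begin{proof}
Let $E\subset\cH_{n,K}$. For each word $w$ that occurs in $E$, choose $z^w\in E$ at which $1/J$ is at least half of its supremum. Consider the relaxed segments with word $w$ whose end velocities are within $\frac12e^{-2AK}$ of those of $z^w$. By Lemma \ref{lem:pert} with $\cP=\{0,n\}$, they are virtual and satisfy $\sigma\geq\sigma(z^w)/e\gg1/J(z^w)$. Fix $i$, and let $\Omega_w$ be the set of their states $(\nn_i,v_i)$. By \eqref{density},
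\[
\mu(\Omega_w)\gg e^{-4A(d-1)K}/J(z^w).
\]

\emph{The sets $\Omega_w$ are disjoint.} Otherwise two of our virtual segments $z',z''$, with different words, have the same state at collision $i$. Follow them from there until they first separate. Suppose this happens in the future, during flight $l$, and that $z'$ reaches its next ball first; the other cases are symmetric. Then the flight of $z''$ crosses this ball, at distance at most
\[
1-\tfrac12(c_{l+1}')^2\leq1-\tfrac18\theta_{l+1}^2
\]
from its centre. But this flight is within $\max(\theta_l^2,\theta_{l+1}^2)/100\leq\theta_{l+1}^2/50$ of a true flight. As the numbers $\theta_l$ do not depend on the word, this is a contradiction.

It follows that $Z(E)\ll e^{4A(d-1)K}\mu(\bigcup_w\Omega_w)$, which proves the first bound. For the second we may assume that $n$ is large. The $i$th flight of each of our virtual segments is within $e^{-\eps n/4}$ of that of $z^w$. Its line is thus within $2e^{-\eps n/4}$ of being tangent to a third ball. By Lemma \ref{lem:graze}, that ball is at distance $\ll e^{2(d-1)K}/r$ from $a_i$. Lemma \ref{lem:tangent} now gives $\mu(\bigcup_w\Omega_w)\ll e^{2(d-1)K-\eps n/4}$.
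\end{proof}

\begin{prop}\label{prop:Z}
Uniformly in $n$, $K$ and $s>0$,
\[
Z_n\ll1,\qquad Z(\cS_n\setminus\cH_{n,K})\ll e^{-\eps K/4},\qquad Z(z\in\cS_n:\min c_i\leq s)\ll(n+1)s^{1/4}.
\]
\end{prop}

\begin{proof}
Let $K$ be so large that $e^{-\eps K}<\gamma$. Suppose that the first collision of $z\in\cS_n$ is not $K$-hyperbolic. If (b) fails at $i$, then $i>K$. Let $k$ be the first regular collision at or after $i$. At least $k/2$ of the collisions $0,\ldots,k$ are irregular, so \eqref{many} applies to this initial segment. If instead (a) fails at $i$, then $i$ lies strictly between two consecutive regular collisions $j$ and $j+l$. To the segment between them we apply \eqref{exc} with $s=e^{-\eps(K+j)}$. The last collision of $z$ is treated in the same way. By \eqref{submult},
\begin{equation}\label{renewal}
Z(\cS_n\setminus\cH_{n,K})\ll\sum_{K<k\leq n}2^{-k}Z_{n-k}+\sum_{\substack{j\geq0,\ l\geq1\\ j+l\leq n}}e^{-\eps(K+j)/4}\,2^{-l}Z_jZ_{n-j-l}.
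\end{equation}

Assume that $Z_n\leq Me^{hn}$ for all $n$ and all $r\leq r_1$, with $h\geq0$. By \eqref{crude} this is true for some $M$ and $h$. Put $h':=\max(0,h-\eps/8)$. Use the assumption for the factor $Z_j$ in \eqref{renewal}, and add the bound of Lemma \ref{lem:virtual}. This gives
\[
Z_n\leq Ce^{A_1K}+\sum_{k=1}^nb_kZ_{n-k},\qquad\sum_{k\geq1}b_ke^{-h'k}\ll2^{-K}+Me^{-\eps K/4},
\]
with $b_k\geq0$ independent of $n$. Choose $K$, in terms of $M$, so that the last sum is at most $\frac12$. Induction on $n$ then yields $Z_n\leq2Ce^{A_1K}e^{h'n}$. After finitely many repetitions we reach $h=0$, which is the first claim.

The second claim now follows from \eqref{renewal}. For the third we may assume $s<\gamma$. Cut the segment at the regular collisions nearest to a collision with $c_i\leq s$, and use \eqref{submult}, \eqref{exc} and the first claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pair}]
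On the event in question we have $v_0\in U_x$ and $v_k\in U_y$. By Lemma \ref{lem:graze}, also $c_1\leq s_x$ and $c_k\leq s_y$, where $s_x:=Cx^{-1/(2d-2)}$. Let $E_v$ be the set of segments with collisions $1,\ldots,k$ that satisfy these two inequalities and have $v_0=v$. By \eqref{density} and \eqref{Ux}, the probability of the event is $\ll x^{-1}\sup_vZ_{U_y}(E_v)$.

By \eqref{exc} and \eqref{Ux}, the segments without regular collisions contribute $\ll y^{-1}\min(s_x,s_y)^{1/4}$ to $Z_{U_y}(E_v)$. Cut each of the others at its first and last regular collisions $j\leq j'$. By \eqref{submult}, \eqref{exc} and Proposition \ref{prop:Z}, they contribute
\[
\ll\sum_{1\leq j\leq j'\leq k}2^{-j}s_x^{1/4}\cdot Z_{j'-j}\cdot2^{-(k-j')}s_y^{1/4}y^{-1}\ll y^{-1}(s_xs_y)^{1/4}.
\]
Both contributions are $\ll y^{-1}(xy)^{-\eta}$.
\end{proof}

\section{Good collisions}\label{sec:good}

Let $G_j^K$ be the event that collision $j$ of the full orbit is $K$-good.

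\begin{prop}\label{prop:good}
We have $1-\mu(G_0^K)\ll e^{-\chi K}$. Furthermore there is $K_0$ such that the events $G_j:=G_j^{K_0}$ satisfy $\mu(G_j)\geq\frac12$ and
\begin{equation}\label{LD}
\mu\big(G_j\text{ fails for more than }m/10\text{ indices }j\in[0,m)\big)\ll e^{-\chi m}.
\end{equation}
\end{prop}

\begin{proof}
Call $z\in\cS_n$ \emph{bad} if one of the following holds: at least $n/8$ of its collisions are irregular; $\min c_i<e^{-\eps n/4}$; or $\delta_i<e^{-\eps n/4}$ for some $i\in[n/4,3n/4]$. Then
\begin{equation}\label{bad}
Z(z\in\cS_n:z\text{ is bad})\ll e^{-\chi_1n}
\end{equation}
for some $\chi_1>0$. For the first two conditions this follows from \eqref{many} and Proposition \ref{prop:Z}. For the third, take $K=\lceil\eps n/(8A_1)\rceil$. Proposition \ref{prop:Z} disposes of the segments outside $\cH_{n,K}$ and of those with $\min c_i<e^{-K}$, and Lemma \ref{lem:virtual} applies to the rest.

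Next, let $K\geq2$ and suppose that collision $j$ is not $K$-good. We claim that it lies in a bad segment of length at least $2K$. Let (a), (b) or (c) fail at $i$, and put $k=K+|i-j|$. Take the shortest segment with regular ends that contains the collisions $i-k,\ldots,i+k$, and let $n\geq2k$ be its length. If $n\geq4k$, it has at least $n-2k-2\geq n/8$ irregular collisions. If $n<4k$, the failure of (a), (b) or (c) makes it bad. This proves the claim. By \eqref{muZ} and \eqref{bad}, $1-\mu(G_0^K)\ll\sum_{n\geq2K}ne^{-\chi_1n}$.

For \eqref{LD}, we may discard the event that a bad segment of length $\geq m$ meets $[0,m)$, since its probability is exponentially small. On the rest of the event in \eqref{LD}, more than $m/10$ indices are covered by bad segments of length $\geq2K_0$ contained in $[-m,2m]$. A minimal cover splits into two families of pairwise disjoint intervals. One of the families has lengths $n_1,\ldots,n_l$ with $\sum n_i\geq m/40$. The gaps between its members have regular ends. By \eqref{muZ}, \eqref{submult}, \eqref{bad} and $Z_n\ll1$, the probability that a given family consists of bad segments is $\ll\prod_i(Ce^{-\chi_1n_i})$. The sum over all families is
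\[
\ll e^{-\chi_1m/80}\Big(1+C\sum_{n\geq2K_0}e^{-\chi_1n/2}\Big)^{3m+1},
\]
which is exponentially small in $m$ if $K_0$ is large.
\end{proof}

\section{Stretched exponential mixing}\label{sec:mix}

We first show that two good orbits which share a long word can exchange their futures. For a word $u$ of length $2m$, let $[u]$ be the event that $(\kappa_{-m},\ldots,\kappa_{m-1})=u$.

\begin{lem}\label{lem:swap}
There is a constant $A_2$ such that, for $m\geq A_2K$, $E,E'\in\cF_0$, $H,H'\in\cF^0$ and $G=G_0^K\cap[u]$,
\[
\mu(G\cap E\cap H)\,\mu(G\cap E'\cap H')\leq\big(1+Ce^{-\eps m/4}\big)\,\mu([u]\cap E\cap H')\,\mu([u]\cap E'\cap H).
\]
\end{lem}

\begin{proof}
By approximation we may assume that the four events depend only on $\kappa_{-n},\ldots,\kappa_{n-1}$ for some $n\geq m$. Let $z,z'$ be segments with collisions $-n,\ldots,n$ and central word $u$, such that collision $0$ is $K$-good in both. Let $z''$ be a relaxed segment that has the incoming velocity and the letters $\kappa_i$, $i<0$, of $z$, and the letters $\kappa_i$, $i\geq0$, and the outgoing velocity of $z'$.

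We compare $z''$ with either $z$ or $z'$ on the collisions $-m,\ldots,m$. Take $A_2\geq8$. For $|i|\leq m/4$, conditions (a) and (b) give $c_i\geq e^{-\eps m/2}$ and $N(\pm m,i)\geq3m/16$. By Lemma \ref{lem:contract},
\begin{equation}\label{close}
\Delta_i\ll e^{-9\eps m}\qquad(|i|\leq m/4).
\end{equation}
Apply Lemma \ref{lem:pert} to $z$ and $z''$ on the collisions $-n,\ldots,0$, with $\cP=\{0\}$ and $\alpha=0$. For $A_2$ large, it shows that this half of $z''$ is a true segment and that $\sum_{i<0}|\log(J_i/J_i'')|\ll e^{-\eps m/4}$.

Next apply Lemma \ref{lem:distort} to $z'$ and $z''$ on the collisions $-\lfloor m/4\rfloor,\ldots,0$. At least $m/16$ of these are regular for $z'$. With \eqref{close}, we find that the curvatures $B_0^-$ of $z'$ and $z''$ differ by $O(e^{-\eps m})$. So Lemma \ref{lem:pert} applies to $z'$ and $z''$ on the collisions $0,\ldots,n$, with $\cP=\{0\}$ and $\omega=0$. This half of $z''$ is thus also a true segment, and $\sum_{i\geq0}|\log(J_i'/J_i'')|\ll e^{-\eps m/4}$.

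Define $z'''$ in the same way, with $z$ and $z'$ interchanged. Then
\[
\sigma(z)\sigma(z')\leq\big(1+Ce^{-\eps m/4}\big)\sigma(z'')\sigma(z''').
\]
The map $(z,z')\mapsto(z'',z''')$ merely permutes letters and end velocities. The lemma follows from \eqref{density}.
\end{proof}

\begin{prop}\label{prop:memory}
Let $\Upsilon_t$ be the total variation distance on $\cF^t$ between $\mu(\,\cdot\mid\cF_t)$ and $\mu(\,\cdot\mid\kappa_{t-2m},\ldots,\kappa_{t-1})$. Then $\Exp\Upsilon_t\ll e^{-\chi m}$.
\end{prop}

\begin{proof}
Take $t=m$ large and $K=\lfloor m/A_2\rfloor$, and let $E'$ and $H'$ be the whole space in Lemma \ref{lem:swap}. Put $\mu_u=\mu(\,\cdot\mid[u])$, $g=\mu_u(G_0^K)$ and $\epsilon=Ce^{-\eps m/4}$. The lemma says that the measure $(1+\epsilon)^{-1}g\,\mu_u(G_0^K\cap\cdot\,)$ is dominated by the product of the past and future marginals of $\mu_u$. It is also dominated by $\mu_u$, and its mass is $g^2/(1+\epsilon)$. So $\mu_u$ is within $\epsilon+2(1-g)$ of this product in total variation. Average over $u$ and use Proposition \ref{prop:good}.
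\end{proof}

The next proposition is a Doeblin condition. For radii that are not small, its proof uses the following result of Sinai and Chernov \cite{SC}, whose proof was completed for algebraic scatterers by B\'alint, Chernov, Sz\'asz and T\'oth \cite{BCST02}; see also \cite{CH}.

\begin{thm}\label{thm:K}
For each $r\in(0,r_{\max})$, the collision map is a K-automorphism with respect to $\mu$.
\end{thm}

\begin{prop}\label{prop:doeblin}
For each $r$ there are $L\geq1$, $p_*>0$ and a probability measure $\nu$ on $\cF^L$ such that
\begin{equation}\label{doeblin}
\mu(E\cap H)\geq p_*\,\mu(E\cap G_0)\,\nu(H)\qquad(E\in\cF_0,\ H\in\cF^L).
\end{equation}
There is $r_0>0$ such that for $r\leq r_0$ one can take $L=3$ and $p_*$ independent of $r$.
\end{prop}

\begin{proof}
\emph{Small $r$.} Let $s=\frac14e^{-2AK_0}$. Let $z$ be a segment with collisions $-n,\ldots,0$ whose last collision is $K_0$-good. Let $z'$ be a segment with collisions $3,\ldots,n$ whose first collision is $K_0$-good. We connect them by three clear vectors $b_0,b_1,b_2$ of length at most $1/r$. The direction of $b_0$ is chosen within $s$ of the outgoing velocity of $z$, and that of $b_2$ within $s$ of the incoming velocity of $z'$. The direction of $b_1$ is chosen in a cap of radius $s$ at distance at least $\frac12$ from these two caps. (We may assume $A$ large, so that $s$ is small.) By Lemma \ref{lem:clear} there are $\gg r^{-3(d-1)}$ choices.

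Let $z''$ be a relaxed segment with the concatenated word, the incoming velocity of $z$, and the outgoing velocity of $z'$. For $i=0,1,2$, the velocity $v_i''$ is within $O(r^{1/d})$ of the direction of $b_i$, and flight $i$ is unobstructed. Hence $c_1'',c_2''\geq\frac15$ for small $r$. Lemma \ref{lem:pert} applies to the collisions $-n,\ldots,0$. It also applies to the collisions $3,\ldots,n$, because the curvature of $z''$ before collision $3$ is at most $1/\tau_2''\ll r^{1/d}$. So $z''$ is a true segment.

For $i=0,1,2$ we have $c_i''\gg1$ and hence $J_i''\ll r^{1-d}$. The remaining factors are controlled by Lemma \ref{lem:pert}, and the last factor $\det B_0^+$ for $z$ is $\gg1$. Therefore $\sigma(z'')\gg r^{3(d-1)}\sigma(z)\sigma(z')$, and
\[
\sum_{b_0,b_1,b_2}\sigma(z'')\gg\sigma(z)\sigma(z').
\]
Extend the sum to all triples that give a true segment. The left side then depends only on the two words and the two outer end velocities. Integrate over all four end velocities, and sum over the words. By \eqref{density}, we get $\mu(E\cap H)\gg\mu(E\cap G_0)\,\mu(H\cap G_3)$ for cylinder events $E\in\cF_0$ and $H\in\cF^3$, and hence for all such events. This is \eqref{doeblin} with $\nu=\mu(\,\cdot\mid G_3)$.

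\emph{Arbitrary fixed $r$.} Take $K=K_0$ in Lemma \ref{lem:swap}, and fix $m$ so that the factor there is at most two. Then, for $E\in\cF_0$ and $H\in\cF^0$,
\begin{equation}\label{min2}
2\mu([u]\cap E\cap H)\geq\mu(G_0\cap[u]\cap E)\,\mu(G_0\cap[u]\cap H).
\end{equation}
By (a) and Lemma \ref{lem:graze}, only finitely many $u$ have $\mu(G_0\cap[u])>0$. The variable $\kappa_0$ has finite mean and hence finite entropy, so $\bigcap_L\cF^L$ is trivial by Theorem \ref{thm:K}. Thus $\mu(G_0\cap[u]\mid\cF^L)\to\mu(G_0\cap[u])$ in $L^1$ as $L\to\infty$. For large $L$, there are therefore $H_0\in\cF^L$ with $\mu(H_0)\geq\frac12$ and $p>0$ such that all these finitely many conditional probabilities exceed $p$ on $H_0$. For $H\in\cF^L$, the last factor in \eqref{min2} is then at least $p\,\mu(H\cap H_0)$. Summing over $u$ gives \eqref{doeblin} with $\nu=\mu(\,\cdot\mid H_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mix}]
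Let $m$ be large and $\ell=3m+L$. We construct two copies of the process $(\kappa_i)$, starting from independent pasts at time zero, in $m$ rounds of length $\ell$. In each round we sample the next $\ell$ letters of each copy from its conditional law given its own past. We couple the two samples so as to maximize the probability that their last $2m$ letters agree. The first time they agree, we stop the rounds and sample the two entire futures from a maximal coupling of their conditional laws. If no round succeeds, we continue independently.

Each copy has law $\mu$, and the second is independent of the past of the first at time zero. So $\beta(m\ell)$ is at most the probability that the copies differ at some index $\geq m\ell$.

Call a past at time $t$ \emph{favourable} if the average of $\mu(G_j\mid\cF_t)$ over $j\in[t,t+m)$ is at least $\frac45$. By \eqref{LD} and Markov's inequality, this fails with probability $\ll e^{-\chi m}$. Suppose that both pasts are favourable at the start $t$ of a round. Then there is $j\in[t,t+m)$ such that $\mu(G_j\mid\cF_t)\geq\frac12$ for both. By \eqref{doeblin}, shifted to time $j$, both conditional laws on $\cF^{j+L}$ dominate $p_*/2$ times the same probability measure. Since $j+L\leq t+\ell-2m$, the round succeeds with probability at least $p_*/2$.

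If a round ending at time $t$ succeeds, the final coupling fails with conditional probability at most the sum of the values of $\Upsilon_t$ for the two copies. Summing over the $m$ possible values of $t$ and using Proposition \ref{prop:memory}, we obtain
\[
\beta\big(m(3m+L)\big)\leq(1-p_*/2)^m+Cme^{-\chi m}.
\]
As $\beta$ is non-increasing, the theorem follows. For $r\leq r_0$ all constants are independent of $r$.
\end{proof}

The proof of Theorem \ref{thm:stat} is now complete.

\section{General initial data}\label{sec:initial}

We return to the two regimes of Section \ref{sec:outline}. Call a family of probability densities $g_r$ with respect to $\mu$ \emph{admissible} if the following holds. For each $\epsilon>0$ there are $m$ and $M$ such that $g_r$ is eventually within $\epsilon$, in $L^1(\mu)$, of a function $h_r(\kappa_{-m},\ldots,\kappa_m)$ with values in $[0,M]$. For fixed $r$ every density is admissible, since the $\kappa_i$ determine the orbit. Events whose $\mu$-probability tends to zero also have probability tending to zero under $g_r\mu$.

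\begin{lem}\label{lem:initial}
Theorem \ref{thm:stat} remains valid under $g_r\mu$ for every admissible family $g_r$.
\end{lem}

\begin{proof}
Let $\ell=\lceil\log n\rceil$. Replacing $X_0,\ldots,X_{\ell-1}$ by zero changes $S_n$ by a quantity that tends to zero in probability. A bounded functional of the modified curve is $\cF^\ell$-measurable, so its covariance with $h_r$ is $O(M\beta(\ell-m-1))\to0$. Now let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
The curves $\YY_{n,r}$ and $S_n$ differ by at most $2r/\sqrt{n\log n}$, so it suffices to check admissibility. In case (ii) it is automatic. In case (i) the density is a fixed integrable function of $v_0$. Approximate it by a continuous function, and use
\begin{equation}\label{dir}
\big|v_0-\kappa_0/|\kappa_0|\big|\ll r^{1/d}. \qedhere
\end{equation}
\end{proof}

\section{From discrete to continuous time}\label{sec:time}

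\begin{proof}[Proof of Theorems \ref{thm:joint} and \ref{thm:fixed}]
We give the label $0$ to the last collision before time zero, which exists almost surely for a particle outside the spheres. Let $\phi_r$ be the density of the initial state, reduced modulo the lattice, with respect to the normalized Liouville measure. The state at collision $0$ has density
\[
g_r=\xib_r^{\,-1}\int_0^{\xi_0}\phi_r(\text{state at time }s\text{ after this collision})\,ds
\]
with respect to $\mu$. For fixed $r$ this density is admissible.

For $r\to0$ we may assume, by approximation in total variation, that $\Lambda$ has a continuous, compactly supported density $\phi(\xx,v)$. The probability of starting inside a sphere then tends to zero, and we condition on the complementary event. By convergence of Riemann sums, $\phi_r$ is uniformly within $o(1)$ of $\overline\phi(v):=\int\phi(\xx,v)\,d\xx$. By \eqref{dir}, $g_r$ is within $o(1)$ in $L^1(\mu)$ of
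\[
\xib_r^{\,-1}\,|X_0|\;\overline\phi(\kappa_0/|\kappa_0|).
\]
The variables $|X_0|$ are uniformly integrable by Proposition \ref{prop:tail}, so the family $g_r$ is admissible. In both regimes, therefore, $S_n\Rightarrow(\xib D)^{1/2}\WW$ by Lemma \ref{lem:initial}.

Next, $n^{-1}\sum_{i<n}\xi_i\to\xib$ in probability. For fixed $r$ this is the ergodic theorem, which applies by Theorem \ref{thm:mix} because the $\kappa_i$ determine the orbit. For $r\to0$, replace $\xi_i$ by $|X_i|$ at a cost of at most $2r$, truncate at a large constant, and use Chebyshev's inequality with Theorem \ref{thm:mix}.

Let $\Phi$ be the inverse of the piecewise linear function that interpolates $j\mapsto\sum_{i<j}\xi_i$, and let $t_0\leq\xi_0$ be the time elapsed between collision $0$ and time zero. The law of large numbers and monotonicity give
\[
\sup_{t\in[0,1]}\big|T^{-1}\Phi(tT+t_0)-t/\xib\,\big|\to0
\]
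in probability. Moreover,
\[
\big|\xx(tT)-\xx(0)-S(\Phi(tT+t_0))\big|\leq\xi_0+2r .
\]
Take $n=\lceil2T/\xib\rceil$. Up to an error that tends to zero uniformly in probability, $\XX_{T,r}(t)$ equals $(2/\xib)^{1/2}S_n$ evaluated at a random time which converges uniformly to $t/2$. Since the limit of $S_n$ has continuous paths, $\XX_{T,r}$ converges weakly to $t\mapsto(2D)^{1/2}\WW(t/2)$. This process has the law of $D^{1/2}\WW$.
\end{proof}

\end{document}
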